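\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{mtheorem}[theorem]{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{exmp}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\bt}{\mathbf t}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Pseudo-hyperbolic manifolds without geodesic fibrations]
{Compact pseudo-hyperbolic manifolds without totally geodesic fibrations}
\author{Claude}
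\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed, complete semi-Riemannian $7$-manifold of index $3$ and
constant curvature $-1$, no finite cover of which is foliated by timelike
totally geodesic $3$-manifolds. It is joined to a quotient of the quaternionic
Hopf submersion by a path of complete metrics of curvature $-1$. Thus Tholozan's
geometric fibration conjecture fails in constant curvature, even up to finite
covers and even for deformations of standard quotients.
\end{abstract}
\maketitle

\section*{Introduction}

Escobales \cite{esc} and Ranjan \cite{ran} characterized the Hopf fibrations of
round spheres as the Riemannian submersions with totally geodesic fibres. Magid
\cite{mag} treated anti-de Sitter space. B\u adi\c toiu and Ianu\c s \cite{bi}
proved that, over a Riemannian base, the only semi-Riemannian submersions of a
pseudo-hyperbolic space with connected totally geodesic fibres are
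$$H^{2k+1}_1\to\mathbb CH^k,\qquad H^{4k+3}_3\to\HH H^k,\qquad H^{15}_7\to H^8(-4).$$
Indefinite bases were added in \cite{bad}.

Each of these submersions is invariant under a transitive group. Dividing by a
cocompact lattice of that group gives the \emph{standard} compact space forms
(see \cite{kul}, \cite{kmt}). There are also nonstandard ones, found by Goldman
\cite{gol} and Salein \cite{sal} for $H^3_1$. For $H^7_3$ they arise from small
deformations, by work of Kassel \cite{kas} and of Kannaka and Kobayashi
\cite{kk}. The submersion does not survive such a deformation, but one expects
its totally geodesic fibres to do so. Gu\'eritaud and Kassel \cite{gk} proved
that, up to a finite cover, every compact quotient of $H^3_1$ is fibred by
timelike geodesics.

Tholozan's \emph{geometric fibration conjecture} (\cite[\S 8]{tho}; see
\cite[\S 1]{kmt}) extends this statement to reductive homogeneous spaces $G/H$.
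It predicts that a torsion-free group acting properly and cocompactly on $G/H$
preserves a smooth fibration by translates of the maximal compact subspace. For
$H^m_s$ these translates are the timelike totally geodesic $s$-spheres. The
conjecture holds for $SO(2n,2)/U(n,1)$ by \cite{mst} and \cite{kt}. It motivated
the recent nonexistence theorems of Kassel, Morita and Tholozan \cite{kmt}, who
list it as open.

In \S 2 we show that the conjecture is false for $H^7_3$. Every closed
arithmetic hyperbolic $4$-manifold has a finite cover over which the standard
$S^3$-bundle can be deformed, through complete metrics of curvature $-1$, until
no finite cover of it has a foliation by timelike totally geodesic
$3$-manifolds. The metrics so obtained cannot be approximated by fibred ones:
the conclusion holds on an open set of holonomy representations (main theorem
\ref{main}).

The proof in \cite{gk} rests on a Kirszbraun-type extension theorem. We first
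show that the corresponding extension property fails in $H^7_3$. There is a
finite configuration of degenerate fibres, compatible in pairs, such that no
totally geodesic sphere through a certain point is compatible with all of them.
We then realize this configuration in a cocompact group. For this we use the
bending construction of Johnson and Millson \cite{jm}, with very large
parameters, along pairs of orthogonal hypersurfaces (for other uses of
intersecting hypersurfaces see \cite{mon}). The pairs are kept apart by the
separability theorems of \cite{bhw} and \cite{min}. Properness follows from a
local-to-global argument of the kind used for Anosov representations in
\cite{klp} and \cite{bps}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries and examples}

We write $x\cdot y$ and $|x|$ for Euclidean products and norms, and $xy^T$ for
the operator $v\mapsto(y\cdot v)x$. Indefinite products are denoted by
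$\ip{\cdot}{\cdot}$. Determinants of maps of $\HH=\R^4$ are real determinants.
The letters $c,C$ denote positive constants.

\begin{defn}
Give $V=\HH\oplus\HH$ the quadratic form $-|v|^2+|w|^2$, and let $H^7_3$ be the
level set $-1$. The negative definite $4$-planes of $V$ are the graphs
$E_B=\{(v,Bv)\}$ of the real linear maps $B$ with $\|B\|<1$. They cut out the
timelike totally geodesic $3$-spheres of $H^7_3$. A \emph{geodesic fibration} is
a set $\F$ of such planes with the property that each $z\in H^7_3$ lies in
exactly one of them, $E(z)$, and that $E(z)$ depends continuously on $z$.
\end{defn}

A smooth foliation of $H^7_3$ by timelike totally geodesic $3$-manifolds gives a
geodesic fibration. Indeed, let $E(z)$ be spanned by $z$ and the tangent space
of the leaf. For fixed $E$, the set $\{z\in E\cap H^7_3: E(z)=E\}$ is open and
closed in the sphere $E\cap H^7_3$.

Let $G$ be the connected spin group of $V$, and let $K$ be the stabilizer of
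$E_0$. We recall some standard facts about the half-spin modules $S^+$ and
$S^-$. Each has dimension $8$ and carries a $G$-invariant product of signature
$(4,4)$. Each also has a $K$-invariant Euclidean norm for which the functional
$\ip{s}{\cdot}$ has norm $|s|$. By triality, the Lie algebra of $G$ is
$\mathfrak{so}(S^+)$, and $S^-$ is a half-spin module for it.

Every $g\in G$ lies in $K\exp(\mu)K$ for a unique $\mu$ with
$\mu_1\geq\mu_2\geq\mu_3\geq|\mu_4|$. Here $\mu$ is regarded as a diagonal
matrix, and
$$\exp(\mu)(v,w)=(\cosh\mu\,v+\sinh\mu\,w,\ \sinh\mu\,v+\cosh\mu\,w).$$
The singular values of $g$ on $S^+$ and on $S^-$ are the numbers
$\exp\frac12(\pm\mu_1\pm\mu_2\pm\mu_3\pm\mu_4)$, with an even and an odd number
of minus signs respectively. Let $\|g\|_\pm$ be the operator norm on $S^\pm$.

\begin{defn}
We put
$$\om(g)=\log\|g\|_+-\log\|g\|_-=\mu_4 .$$
For $E=hE_0$ and $E'=h'E_0$ we put $\om(E,E')=\om(h^{-1}h')$.
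\end{defn}

The function $\om(E,E')$ is continuous and $G$-invariant. Since
$\exp(\mu)E_0=E_{\tanh\mu}$, we have
\begin{equation}\label{zero}
\om(E,E')=0\iff E\cap E'\neq0 .
\end{equation}
Multiplying $g$ on either side by elements of a compact set changes $\om(g)$ by
a bounded amount.

The null $4$-planes of $V$ are the graphs of the maps $U\in O(4)$. They
correspond to the null lines of $S^+$ if $\det U=1$, and to those of $S^-$ if
$\det U=-1$. Let $s_U$ be a unit vector on the line corresponding to $U$. Then
$|gs_U|^2$ is the factor by which $g$ multiplies Euclidean volume on the graph
of $U$.

\begin{lemma}\label{spin}
Put $\Delta_B=\det(1-B^TB)^{-1/2}$.
\begin{itemize}
\item[(a)] If $hE_0=E_B$, then $|h^{-1}s_U|^2=\Delta_B\,|\det(U-B)|$ and
$\|h^{-1}\|_\pm^2=\|h\|_\pm^2\leq16\Delta_B$.
\item[(b)] If $\det U=\det U'$, then $16\ip{s_U}{s_{U'}}^2=|\det(U-U')|$.
\end{itemize}
\end{lemma}
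\begin{proof}
For (a) we may take $h=\exp(\mu)$, so that $B=\tanh\mu$ and
$\Delta_B=\prod\cosh\mu_\nu$. The bound on the norms is then clear. The second
component of $h^{-1}(v,Uv)$ is $\cosh\mu\,(U-B)v$. On every null plane, the
projection to the second component is a similarity of ratio $1/\sqrt2$. This
gives the formula.

For (b) take $B=(\tanh t)\,U'$ and let $t\to\infty$. On the module containing
$s_{U'}$, the operator $e^{-2t}h$ converges, along a subsequence, to an operator
of norm one with image $\R s_{U'}$. Since $h^{-1}$ is the adjoint of $h$ for
$\ip{\cdot}{\cdot}$, we get $e^{-2t}|h^{-1}s_U|\to|\ip{s_U}{s_{U'}}|$. Now use
(a) and $\Delta_B\sim e^{4t}/16$.
\end{proof}

\begin{exmp}\label{hopf}
Let $L=Sp(1,1)\subset G$. The planes $\{(v,av)\}$, with $a\in\HH$ and $|a|<1$,
form an $L$-invariant geodesic fibration. This is the Hopf submersion
$H^7_3\to\HH H^1$. A torsion-free cocompact lattice $\Gamma\subset L$ gives the
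standard $S^3$-bundle $\Gamma\backslash H^7_3\to\Gamma\backslash\HH H^1$.
\end{exmp}

We rescale the base to curvature $-1$ and call it $H^4$. Its distance is $d$,
its origin is $o$, and its ideal boundary is the unit sphere $S^3\subset\HH$.
The translation of length $t$ from $o$ towards $a\in S^3$ has
$\mu=\frac t2(1,1,1,1)$. Hence
\begin{equation}\label{std}
\|h\|_+=e^{d(o,ho)},\qquad\|h\|_-=e^{d(o,ho)/2}\qquad(h\in L).
\end{equation}

On $S^+$ this translation has eigenvalues $e^{t},e^{-t}$ and six times $1$, and
its expanding line is $\R s_a$. So $S^+$ is the sum of the vector representation
of $L=Spin(4,1)$ and a trivial one. We choose a basis $e_0,\dots,e_7$ of $S^+$,
orthonormal for both products, in which $e_0,e_5,e_6,e_7$ are timelike and $L$
fixes $e_5,e_6,e_7$. We identify $H^4$ with the hyperboloid sheet through
$o=e_0$ in the span $\R^{4,1}$ of $e_0,\dots,e_4$.

On $S^-$ the translation is $\exp(tJ_a/2)$, where $J_a$ is a symmetric
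involution depending linearly on $a$. By polarization, $J_a$ and $J_{a'}$
anticommute when $a\perp a'$. The expanding space of $J_a$ is null. By lemma
\ref{spin}, its unit vectors correspond to the null planes that meet the graph
of $a$ in dimension $3$. They are therefore the vectors $\pm s_{a\sigma_\psi}$,
where $\psi\in S^3$ and
$$\sigma_\psi(v)=v-2(\psi\cdot v)\psi=-\psi\bar v\psi .$$
The group $L\cap K=Sp(1)\times Sp(1)$ acts on the pairs $(a,\psi)$ by
$(a,\psi)\mapsto(qa\bar p,p\psi)$. This action is transitive.

\begin{defn}
A \emph{wall} is a pair $w=(e,\nu)$, where $e\in\R^{4,1}$ is a unit spacelike
vector and $\nu\in\{1,2\}$. In geometric statements we identify $w$ with the
hyperplane $e^\perp\cap H^4$. Let $b_w(t)$ be the one-parameter subgroup of $G$
acting on $S^+$ as the boost in the plane of $e$ and $e_{4+\nu}$, with
$$b_w(t)e=\cosh t\ e+\sinh t\ e_{4+\nu}.$$
A \emph{cross} is an $L$-translate of the pair of walls $\{(e_1,1),(e_2,2)\}$.
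\end{defn}

\begin{exmp}\label{bend}
Let $\W$ be a locally finite set of walls in which any two walls that meet form
a cross. Give each wall a weight $t(w)\geq0$. For $x,y\in H^4$ off the walls,
let $b(x,y)$ be the product, from left to right, of the elements
$b_w(\pm t(w))$ met along a generic path from $x$ to $y$. The sign is $+$ when
the path crosses $w=(e,\nu)$ in the direction of $e$. The two subgroups attached
to a cross commute, so $b(x,y)$ does not depend on the path. Walls of weight
zero may be ignored. If $\Gamma\subset L$ preserves $\W$ and the weights, and
$o$ is on no wall, then
$$\rho(\ga)=b(o,\ga o)\,\ga$$
is a homomorphism $\Gamma\to G$. We call it the \emph{bending} of $\Gamma$.
\end{exmp}

From now on $\Gamma_0\subset L$ is a torsion-free cocompact arithmetic lattice.
As the dimension $4$ is even, $\Gamma_0$ is defined by a quadratic form over a
totally real field. Call $u\in L$ \emph{rational} if $ue_1$ and $ue_2$ are
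proportional to vectors defined over that field. The rational elements are dense
in $L$. If $u$ is rational, the stabilizer in $\Gamma_0$ of the wall
$u(e_\nu,\nu)$ acts cocompactly on it. We use the following known results.

\begin{theorem}\label{known}
\begin{itemize}
\item[(a)] If $h_n\to\infty$ in $L$, there are $\ep_n,\ep_n'\to1$ in $L$ such
that $\ep_nh_n\ep_n'\in\Gamma_0$ for all large $n$.
\item[(b)] Every product of finitely many quasiconvex subgroups of $\Gamma_0$ is
closed in the profinite topology.
\item[(c)] A torsion-free discrete subgroup of $G$ that acts properly on $H^7_3$
acts cocompactly if and only if its cohomological dimension is $4$.
\end{itemize}
\end{theorem}

Part (a) follows from the mixing of $L$ on $\Gamma_0\backslash L$ \cite{hm}.
Part (b) is due to Bergeron, Haglund and Wise \cite{bhw} for one subgroup, and
Minasyan \cite[Theorem 1.1]{min} deduces the general case from that one. Part
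(c) is \cite[Corollary 5.5]{kob}.

\begin{lemma}\label{ltg}
Let $Z\subset G$ be compact and let $c,C>0$. There are $R,c',C'>0$ with the
following property. If $g_1,\dots,g_m\in Z$ and
$$\om(g_{l+1}\cdots g_{l'})\geq c(l'-l)-C\qquad\text{whenever }0<l'-l\leq R,$$
then $\om(g_1\cdots g_m)\geq c'm-C'$.
\end{lemma}
\begin{proof}
The ratio of the first two singular values on $S^+$ is
$e^{\mu_3+\mu_4}\geq e^{2\om}$. Let $q$ be large and $R=2q+1$. Cut the sequence
into blocks $G_1,\dots,G_p$ of length $q$ and a shorter remainder. On $S^+$ we
have
$$G_l=\|G_l\|_+\big(u_lv_l^T+O(e^{-2cq})\big)$$
for some unit vectors $u_l,v_l$.

We apply \cite[Lemma 2.5]{bps}. It concerns finite sequences in a compact set
all of whose subproducts have an exponentially large first singular value gap.
It says that for two long consecutive subproducts, the most expanded image
direction of the one applied first makes a definite angle with the contracted
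hyperplane of the other. Thus $|v_l\cdot u_{l+1}|\geq\delta$, where $\delta>0$
depends only on $Z,c,C$.

If $q$ is large, $G_l$ maps a vector within angle $\delta/4$ of $\R u_{l+1}$ to
a vector within angle $\delta/4$ of $\R u_l$, and multiplies its norm by at
least $\frac\delta2\|G_l\|_+$. Since $\|\cdot\|_-$ is submultiplicative,
$$\om(G_1\cdots G_p)\geq p\,\big(cq-C-\log(2/\delta)\big).$$
Choose $q$ so that the bracket is positive. The remainder changes $\om$ by a
bounded amount.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Compact quotients without totally geodesic fibrations}

We begin with the configuration that obstructs fibrations. Let
$0<\theta\leq\pi/6$. For $a\in S^3$ put
$$\psi_a=\bar a\,e^{i\theta}a,\qquad U_a^+=a,\qquad U_a^-=a\sigma_{\psi_a},
\qquad s_a^\pm=s_{U_a^\pm}\in S^\pm ,$$
where $a$ acts by left multiplication. The level sets of $a\mapsto\psi_a$ are
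the Hopf circles $\{e^{it}a\}$. We define
$$P^\pm(a,a')=|\ip{s_a^\pm}{s_{a'}^\pm}|,\qquad D^\pm_B(a)=|\det(U_a^\pm-B)| .$$

\begin{lemma}\label{pair}
We have
$$4P^+(a,a')=|a-a'|^2,\qquad 4P^-(a,a')=|a-a'|^2-|\psi_a-\psi_{a'}|^2 .$$
In particular $P^-\leq P^+$, with equality exactly when $a$ and $a'$ lie on the
same Hopf circle.
\end{lemma}
\begin{proof}
The first formula follows from lemma \ref{spin} (b). For the second, note that
$U_a^-v=-e^{i\theta}a\,\bar v\,\psi_a$. So, up to isometries, $U_a^--U_{a'}^-$
is the map $v\mapsto qv-vp$ with $q=\bar a'a$ and $p=\psi_{a'}\bar\psi_a$. Its
determinant is
$$4(\operatorname{Re}q-\operatorname{Re}p)^2
=\big(|a-a'|^2-|\psi_a-\psi_{a'}|^2\big)^2 .$$
Finally, $|\psi_a-\psi_{a'}|\leq2\sin\theta\,|a-a'|\leq|a-a'|$.
\end{proof}

The planes $E_B$ through the point $z_0=(1,0)\in H^7_3$ are those with $B1=0$.

\begin{lemma}\label{key}
If $\theta$ is small enough, there is $c>0$ such that
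$$\min_{a\in S^3}\big(D_B^+(a)-D^-_B(a)\big)\leq-c\|B\|$$
for all $B$ with $B1=0$ and $\|B\|\leq1$.
\end{lemma}
\begin{proof}
Write $\psi_a=\cos\theta+u\sin\theta$ with $u=\bar aia$, and let $T=1-\bar aB$.
We have $\det(U_a^+-B)\geq0\geq\det(U_a^--B)$, and the determinant is affine
along rank one perturbations. Hence
$$\tfrac12(D_B^+-D_B^-)(a)=\det(T-\psi_a\psi_a^T)
=\det T-\psi_a\cdot\operatorname{adj}(T)\psi_a .$$
Since $T1=1$, Cramer's rule turns this into
\begin{equation}\label{expand}
\tfrac12(D_B^+-D_B^-)=\sin\theta\cos\theta\ \Phi_B+\sin^2\theta\ \Psi_B ,
\end{equation}
where $\Psi_B(a)=\det T-u\cdot\operatorname{adj}(T)u$ and
$$\Phi_B(a)=-\det(u,Ti,Tj,Tk)=-\det(ia,\ ai-Bi,\ aj-Bj,\ ak-Bk).$$
Neither function depends on $\theta$. Both are polynomial in $(a,B)$ and vanish
for $B=0$. In particular $|\Psi_B|\leq C\|B\|$, and it suffices to prove that
$\min\Phi_B\leq-c\|B\|$.

Let $\Phi_B^1,\Phi_B^2,\Phi_B^3$ be the parts of $\Phi_B$ of degrees $1,2,3$ in
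$B$. Then
$$\Phi_B^1(a)=-a\cdot B(\bar aia),\qquad
\Phi^3_B(a)=\det(ia,Bi,Bj,Bk)=\eta_B\cdot ia ,$$
the last equality defining $\eta_B\in\HH$. These two functions are odd in $a$.
The function $\Phi_B^2$ is even. It is a linear combination of components of the
bivectors $ia\wedge av$ with $v\in\{i,j,k\}$, and the isometry $a\mapsto iav$
changes the sign of $ia\wedge av$. Therefore $\Phi_B$ has mean zero on $S^3$.

Next, the linear map $B\mapsto\Phi^1_B$ is injective. Let $v$ be a unit
imaginary quaternion. The planes $\{a:ia=av\}$ and $\{a:ia=-av\}$ are the
eigenspaces of the involution $a\mapsto iav$, so they span $\HH$. If
$\Phi_B^1=0$, then $Bv$ is orthogonal to both, and so $Bv=0$.

For $e\in\HH$ let $B_e(v)=e\operatorname{Im}v$. Direct substitution gives
$\Phi^1_{B_e}(a)=e\cdot ia$ and $\eta_{B_e}=|e|^2e$. Suppose that
$\Phi_B^1+\Phi_B^3=0$. By injectivity, $B=B_{-\eta_B}$. Then
$\eta_B=-|\eta_B|^2\eta_B$, so $\eta_B=0$ and $B=0$.

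Thus the odd part of $\Phi_B$ vanishes only at $B=0$, where its derivative in
$B$ is injective. By compactness, $\max|\Phi_B|\geq c\|B\|$. The functions
$\Phi_B$ lie in a finite-dimensional space of continuous functions of mean zero.
On such a space $-\min\Phi\geq c\max|\Phi|$. This proves the lemma.
\end{proof}

We fix such a $\theta$.

\begin{proposition}\label{config}
There are distinct points $a_\al\in S^3$, $\al\in\{\pm1,\dots,\pm r\}$, and
numbers $c_0>0$ and $0<\tau<1<\kappa$ with $\kappa^2\tau<1$, having the
following properties. Write $P^\pm_{\al\beta}=P^\pm(a_\al,a_\beta)$.
\begin{itemize}
\item[(a)] Let $\al\neq\beta$. If both are negative, then
$P^-_{\al\beta}=P^+_{\al\beta}$. Otherwise $P^-_{\al\beta}\leq\tau P^+_{\al\beta}$.
\item[(b)] For each $B$ with $B1=0$ and $\|B\|<1$, at least two indices $\al>0$
satisfy
\begin{equation}\label{bad}
D^-_B(a_\al)\geq\max\big(D_B^+(a_\al),\,c_0\big).
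\end{equation}
\end{itemize}
\end{proposition}
\begin{proof}
By \eqref{expand}, $D_B^+-D_B^-$ is $C\|B\|$-Lipschitz on $S^3$. By lemma
\ref{key}, it is at most $-c\|B\|/2$ on a ball whose radius does not depend on
$B$. Choose $a_1,\dots,a_r$ on distinct Hopf circles, so that each ball of that
radius contains two of them. At these two points
$$D_B^-\geq D_B^++c\|B\|/2\geq(1-\|B\|)^4+c\|B\|/2 ,$$
which gives (b). Choose $a_{-1},\dots,a_{-r}$ on one further Hopf circle. Then
lemma \ref{pair} gives (a) for some $\tau<1$, and we take $\kappa$ close to $1$.
\end{proof}

We write $s^\pm_\al$ for $s^\pm_{a_\al}$.

\begin{defn}
Let $0\leq\kappa'\leq\kappa$. An element $g\in G$ has \emph{type
$(\al,\kappa')$ up to $\ep$} if, for some number $N(g)>0$ and some choice of the
two signs, $g/N(g)$ is within $\ep$ in operator norm of
$$\pm\,s_\al^+\ip{s^+_{-\al}}{\cdot}\ \text{ on }S^+,\qquad
\pm\,\kappa'\,s_\al^-\ip{s^-_{-\al}}{\cdot}\ \text{ on }S^-.$$
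\end{defn}

In that case $g^{-1}$, being the adjoint of $g$, has type $(-\al,\kappa')$ up to
$\ep$, with the same $N$.

\begin{theorem}\label{obst}
There is $\ep_0>0$ with the following property. Let $\Gamma\subset G$ be an
infinite group such that $\om(\ga)\to+\infty$ as $\ga$ leaves the finite subsets
of $\Gamma$. Suppose that for $\al=1,\dots,r$ it contains an element $g_\al$ of
type $(\al,\kappa)$ up to $\ep_0$. Then no subgroup of finite index in $\Gamma$
preserves a geodesic fibration.
\end{theorem}
\begin{proof}
Suppose that $\Gamma'$ has finite index and preserves $\F$. The map
$E_B\mapsto B1$ is a homeomorphism from $\F$ onto the open unit ball of $\HH$.
So the pairs of distinct members of $\F$ form a connected space. By
\eqref{zero}, $\om$ does not vanish on it. Also $\om(E,\ga E)\to+\infty$ as
$\ga\to\infty$ in $\Gamma'$. Hence
\begin{equation}\label{positive}
\om(E,E')\geq0\qquad\text{for all }E,E'\in\F ,
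\end{equation}
and the same holds for every $G$-translate of $\F$.

For a coset $\la=\Gamma'\ga$, let $\F_\la=\ga^{-1}\F$, and let $E_{B_\la}$ be
the member of $\F_\la$ through $z_0$. Consider the pairs $(\la,\al)$ with
$\al>0$ for which \eqref{bad} holds with $B=B_\la$. There are at least twice as
many such pairs as cosets. So two different pairs $(\la,\al)$ and $(\la',\beta)$
satisfy $\la g_\al=\la'g_\beta$, and necessarily $\al\neq\beta$. The element
$g=g_\al g_\beta^{-1}$ maps $\F_{\la'}$ to $\F_\la$. Write $B=B_\la$,
$B'=B_{\la'}$, $E_B=hE_0$ and $E_{B'}=h'E_0$. By \eqref{positive},
$$\om(h^{-1}gh')\geq0 .$$

Let $P=P^+_{-\al,-\beta}=P^-_{-\al,-\beta}>0$. Up to signs and errors
$O(\ep_0)$, the operator $g/(N(g_\al)N(g_\beta))$ equals
$P\,s^+_\al\ip{s^+_\beta}{\cdot}$ on $S^+$ and
$\kappa^2P\,s^-_\al\ip{s^-_\beta}{\cdot}$ on $S^-$. Put
$N=N(g_\al)N(g_\beta)\sqrt{\Delta_B\Delta_{B'}}$. Lemma \ref{spin} (a) gives
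\begin{align*}
N^{-1}\|h^{-1}gh'\|_+&=P\sqrt{D_B^+(a_\al)D^+_{B'}(a_\beta)}+O(\ep_0),\\
N^{-1}\|h^{-1}gh'\|_-&=\kappa^2P\sqrt{D_B^-(a_\al)D^-_{B'}(a_\beta)}+O(\ep_0),
\end{align*}
with errors uniform in $B$ and $B'$. By \eqref{bad}, the second quantity exceeds
the first by at least $(\kappa^2-1)Pc_0-O(\ep_0)$. For small $\ep_0$ this means
that $\om(h^{-1}gh')<0$, a contradiction.
\end{proof}

We now produce elements of these types by bending. Let $n$ be a large integer.
Let $A\in L$ be the translation of length $n$ from $o$ in the direction
$e_*=(e_1+e_2)/\sqrt2$. Let $A'\in L$ be the translation of length $3n$ in the
direction $e_3$. Put
$$\ell_1=4n,\qquad\ell_2=3n+2\log(\kappa/4),$$
$$\mathcal T=\big([0,\ell_1]\times\{0\}\big)\cup\big(\{0,\ell_1\}\times[0,\ell_2]\big).$$
For $\bt=(t_1,t_2)$ let $b_\bt=b_{(e_1,1)}(t_1)\,b_{(e_2,2)}(t_2)$. Finally, let
$\xi=(e_0+e_*)/\sqrt2$ be the expanding unit vector of $A$ in $S^+$.

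\begin{lemma}\label{limit}
There is a unit vector $\zeta$, independent of $n$, in the expanding space of
$A$ in $S^-$, with the following property. For each $\bt\in\mathcal T$ there are
$N_\bt>0$ and $\kappa_\bt\in[0,\kappa]$, with $\kappa_{(\ell_1,\ell_2)}=\kappa$,
such that as $n\to\infty$, uniformly in $\bt$,
$$N_\bt^{-1}Ab_\bt A'A=
\begin{cases}\xi\xi^T+o(1)&\text{on }S^+,\\
\kappa_\bt\,\zeta\zeta^T+o(1)&\text{on }S^-.\end{cases}$$
\end{lemma}
\begin{proof}
The element $g=b_\bt A'$ is a product of three commuting boosts, and it is
symmetric. We have $\|g\|_+=e^{\max(t_1,t_2,3n)}$. On $S^-$ its eigenvalues are
$\exp\frac12(\pm t_1\pm t_2\pm3n)$, each choice of signs occurring once.
Moreover
$$\xi\cdot g\xi=\tfrac12\cosh3n+\tfrac14\cosh t_1+\tfrac14\cosh t_2
\geq\tfrac18\|g\|_+ .$$
On $S^+$ we have $A=e^n(\xi\xi^T+O(e^{-n}))$. So the first formula holds with
$N_\bt=e^{2n}\,\xi\cdot g\xi$.

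On $S^-$ we have $A=e^{n/2}(p+O(e^{-n}))$, where $p=(1+J_{e_*})/2$. If
$t_1t_2=0$, then $\|g\|_-\leq\|g\|_+$, and the second formula holds with
$\kappa_\bt=0$.

Otherwise $t_1=4n$ and $N_\bt\sim e^{6n}/8$. Let $\eta\in S^-$ be the common
unit eigenvector expanded by all three boosts. Then
$$g=e^{(7n+t_2)/2}\big(\eta\eta^T+O(e^{-t_2}+e^{-3n})\big).$$
The vector $\eta$ is an eigenvector of $J_{e_3}$, which anticommutes with
$J_{e_*}$. Hence $\eta\cdot J_{e_*}\eta=0$ and $|p\eta|^2=1/2$. The second
formula follows, with $\zeta=\sqrt2\,p\eta$ and $\kappa_\bt=4e^{(t_2-3n)/2}$.
\end{proof}

The vectors $\xi,\zeta$ are, up to sign, $s_a$ and $s_{a\sigma_\psi}$ for some
pair $(a,\psi)$. By lemma \ref{spin} (b) and the Cauchy--Schwarz inequality,
$s_U^T=\pm\ip{s_{-U}}{\cdot}$. Since $L\cap K$ is transitive on the pairs
$(a,\psi)$, for each $\al>0$ there are $k_\al,k_\al'\in L\cap K$ such that
$$k_\al\,\xi\xi^Tk'_\al=\pm s^+_\al\ip{s^+_{-\al}}{\cdot},\qquad
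k_\al\,\zeta\zeta^Tk'_\al=\pm s^-_\al\ip{s^-_{-\al}}{\cdot}.$$
By theorem \ref{known} (a), there are $k_{\al,n}\to k_\al$ and
$k'_{\al,n}\to k'_\al$ in $L$ such that
$$\ga_\al=k_{\al,n}\,AA'A\,k'_{\al,n}\in\Gamma_0 .$$
After an arbitrarily small change of $k_{\al,n}$ and $k'_{\al,n}$ that keeps
$\ga_\al$ fixed, we may assume that $u_\al=k_{\al,n}A$ is rational. Put
$$\ga_{-\al}=\ga_\al^{-1},\qquad
u_{-\al}=\ga_\al^{-1}u_\al A'=(k'_{\al,n})^{-1}A^{-1}.$$
Let $\W_0$ be the union of the $r$ crosses $u_\al\{(e_1,1),(e_2,2)\}$, $\al>0$.
Let $F$ be the group generated by the $\ga_\al$, and let $\W_F=F\W_0$.

Consider the quadrants $Q^\pm=\{x\in H^4:\pm x_1>0,\ \pm x_2>0\}$. They are
preserved by $A'$. For $\al>0$ put
$$Y_\al=H^4\smallsetminus u_\al Q^-,\qquad Y_{-\al}=H^4\smallsetminus u_{-\al}Q^+.$$
As $n\to\infty$, the set $Y_{\pm\al}$ shrinks to the boundary point $a_{\pm\al}$.
For large $n$, these $2r$ sets therefore miss $o$ and have disjoint closures in
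$H^4\cup S^3$. Furthermore
$$\ga_\al(H^4\smallsetminus Y_{-\al})=u_\al Q^+\subset Y_\al,\qquad
\ga_{-\al}(H^4\smallsetminus Y_{\al})=u_{-\al}Q^-\subset Y_{-\al},$$
and $\ga_\al$ pairs the half-spaces
$u_{\pm\al}\{\pm(x_1+x_2)\geq0\}\subset Y_{\pm\al}$. The usual ping-pong
argument gives the first two of the following properties.
\begin{itemize}
\item[(P1)] $F$ is a Schottky group, free on $\ga_1,\dots,\ga_r$. The crosses of
$\W_F$ correspond to the edges of its Cayley tree. In $H^4\cup S^3$, their
closures are disjoint from one another and from the limit set of $F$.
\item[(P2)] Each cross cuts $H^4$ into four quadrants. Two opposite quadrants
contain the points of $Fo$ and the crosses that belong to the two halves of the
tree. The other two meet no further wall.
\item[(P3)] If the cross of the edge $(1,\ga_\al)$ has weights
$\bt\in\mathcal T$, then $b(o,\ga_\al o)\ga_\al$ has type $(\al,\kappa_\bt)$ up
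to an error that tends to $0$ as $n\to\infty$, uniformly in $\bt$.
\end{itemize}
For $\al>0$, (P3) follows from lemma \ref{limit}, because
$$b(o,\ga_\al o)\ga_\al=u_\al b_\bt u_\al^{-1}\ga_\al=k_{\al,n}\,Ab_\bt A'A\,k'_{\al,n}.$$
For $\al<0$ it follows by taking inverses.

For $x\in H^4$, let $h_x$ denote any element of $L$ with $h_xo=x$.

\begin{proposition}\label{model}
For each large enough $n$ there are $c,C>0$ with the following property. Give
$\W_F$ any weights such that the pair of weights of each cross lies in
$\mathcal T$. Then, for all $x,y$ off the walls,
$$\om\big(h_x^{-1}b(x,y)h_y\big)\geq c\,d(x,y)-C .$$
\end{proposition}
\begin{proof}
We first choose some constants. For $\al\neq\beta$ put
$$\chi_{\al\beta}=\kappa\,\frac{P^-_{\al\beta}+\delta}{P^+_{\al\beta}-2\delta}.$$
One of the indices $\beta,-\beta$ is positive. So by proposition \ref{config}
(a) we can fix $\delta>0$ so small that the denominators are positive and
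\begin{equation}\label{two}
\chi_{\al\beta}\,\chi_{-\beta,\al'}\leq\vartheta<1
\qquad(\al\neq\beta,\ \al'\neq-\beta)
\end{equation}
for some $\vartheta$.

Let $\mathcal C_\al\subset S^+$ be the set of vectors within angle $\delta$ of
the line $\R s_\al^+$. On $S^-$ use the norms
$|v|_\al=|\ip{s_\al^-}{v}|+\delta|v|$. Choose $\ep\leq\delta^2/2$ so small that
every $g$ of type $(\al,\kappa')$ up to $\ep$ satisfies, for all $\beta\neq-\al$,
\begin{equation}\label{low}
g\,\mathcal C_\beta\subset\mathcal C_\al,\qquad
|gv|\geq N(g)\,(P^+_{-\al,\beta}-2\delta)\,|v|\quad(v\in\mathcal C_\beta).
\end{equation}
For such a $g$ and any $\beta$, the triangle inequality also gives
\begin{equation}\label{up}
|gv|_\beta\leq N(g)\,\kappa\,(P^-_{\beta\al}+\delta)\,|v|_{-\al}\qquad(v\in S^-).
\end{equation}
We take $n$ so large that the error in (P3) is at most $\ep$.

\smallskip
\emph{Claim.} Let $n$ be large. If $y\in Y_\al$ is separated from $o$ only by
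walls of the cross of the edge $(1,\ga_\al)$, then $b(o,y)y\in\mathcal C_\al$.

Let $\al>0$ and write $y=u_\al p$, so that $p\notin Q^-$. Then
$b(o,y)y=k_{\al,n}Aq$, where $q=b_{(t_1,t_2)}p$ for some $t_\nu\geq0$, and
$t_\nu=0$ if $p_\nu<0$. Let $\Sigma$ be the sum of $p_\nu\cosh t_\nu$ over those
$\nu\in\{1,2\}$ with $p_\nu>0$. At most one of $p_1,p_2$ is negative, and
$|p_\nu|<p_0$. Hence
$$\sqrt2\ \xi\cdot q\geq\big(1-\tfrac1{\sqrt2}\big)p_0+\tfrac1{\sqrt2}\Sigma,
\qquad|q|\leq\sqrt2\,(p_0+\Sigma).$$
So $\xi\cdot q\geq|q|/7$, and the angle between $Aq$ and $\xi$ is $O(e^{-n})$,
uniformly in $y$ and in the weights. As $k_{\al,n}\xi\to\pm s^+_\al$, the claim
follows. For $\al<0$ the computation is the same, with $A^{-1}$, $-e_*$ and
$Q^+$ in place of $A$, $e_*$ and $Q^-$.

\smallskip
We now fix $n$. The constants below may depend on $n$, but not on the weights.
Put $g=h_x^{-1}b(x,y)h_y$. Then
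$$\|g\|_+\geq|\ip{o}{go}|=|\ip{x}{b(x,y)y}| .$$
By (P2), the crosses having a wall that separates $x$ from $y$ are the edges of
a reduced path in the tree. Let $m$ be their number.

\emph{Case 1: $m\leq1$.} Summing over the at most two separating walls
$w=(e,\nu)$, we get
$$\ip{x}{b(x,y)y}=\ip xy+\sum(\cosh t(w)-1)\ip xe\ip ye\leq-\cosh d(x,y).$$
Cut the segment $[x,y]$ at the points $p$ where it meets these walls. The
elements $h_p^{-1}b_w(\pm t(w))h_p$ are bounded. So \eqref{std} gives
$\|g\|_-\leq Ce^{d(x,y)/2}$, and therefore $\om(g)\geq d(x,y)/2-C$.

\emph{Case 2: $m\geq2$.} After translating by an element of $F$, the path has
vertices $f_l=\ga_{\al_1}\cdots\ga_{\al_l}$ for $0\leq l\leq m$. Put
$$g_l=f_{l-1}^{-1}\,b(f_{l-1}o,f_lo)\,f_l,\qquad y'=f_m^{-1}y,\qquad
b'=f_m^{-1}\,b(f_mo,y)\,f_m .$$
Then
$$b(x,y)\,f_m=b(x,o)\,g_1\cdots g_m\,b'.$$
By (P3), $g_l$ has type $(\al_l,\kappa_l)$ up to $\ep$, for some
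$\kappa_l\leq\kappa$. The elements $g_l$, $b(x,o)$ and $b'$ lie in a fixed
compact set. In particular, the numbers $N_l=N(g_l)$ are bounded above and
below.

Let $x^*=b(o,x)x$ and $y^*=b'y'$. We apply the claim to the point
$f_{m-1}^{-1}y$ and to the point $f_1^{-1}x$, with the correspondingly
translated weights. This gives
$$g_my^*\in\mathcal C_{\al_m},\qquad g_1^{-1}x^*\in\mathcal C_{-\al_1}.$$
Now $\ip{x}{b(x,y)y}=\ip{g_1^{-1}x^*}{g_2\cdots g_my^*}$. So \eqref{low} yields
$$\|g\|_+\geq C^{-1}e^{d(o,x)+d(o,y')}
\prod_{l=1}^{m-1}N_l\,\big(P^+_{-\al_l,\al_{l+1}}-2\delta\big).$$
On the other hand, \eqref{std} and \eqref{up} yield
$$\|g\|_-\leq Ce^{(d(o,x)+d(o,y'))/2}
\prod_{l=1}^{m-1}N_l\,\kappa\,\big(P^-_{-\al_l,\al_{l+1}}+\delta\big).$$
We divide, group the factors in consecutive pairs, and use \eqref{two}:
$$\om(g)\geq\tfrac12\big(d(o,x)+d(o,y')+m\,|\log\vartheta|\big)-C .$$
Since $d(x,y)\leq d(o,x)+Cm+d(o,y')$, the proposition follows.
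\end{proof}

We fix $n$ so that proposition \ref{model} holds and the error in (P3) is less
than $\ep_0$. The next step is to enlarge $F$ to a lattice without creating any
new local pattern of walls.

\begin{proposition}\label{isolate}
For every $R>0$ there is a subgroup $\Gamma$ of finite index in $\Gamma_0$,
containing $F$, with the following properties.
\begin{itemize}
\item[(a)] The walls of $\Gamma\W_0$ that meet any given ball of radius $R$ all
belong to $\la\W_F$ for a single $\la\in\Gamma_0$.
\item[(b)] For the ball centred at $o$ one can take $\la=1$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\Sigma_w$ be the stabilizer in $\Gamma_0$ of $w\in\W_0$. It acts
cocompactly on $w$, so $\Gamma_0\W_0$ is locally finite. The subgroups $F$ and
$\Sigma_w$ are quasiconvex. Let $\widehat\Gamma_0$ be the profinite completion
of $\Gamma_0$, and let a bar denote closure in it. For $g\in\widehat\Gamma_0$
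put
$$\W(g)=\{\la w:\ w\in\W_0,\ \la\in\Gamma_0\cap g\,\overline F\,\overline\Sigma_w\}.$$
By theorem \ref{known} (b), if $g\in\la\overline F$ with $\la\in\Gamma_0$, then
$\W(g)=\la\W_F$.

We claim that every $\W(g)$ is contained in a $\Gamma_0$-translate of $\W_F$.
This is clear if it has at most one element. Let $\la_1w_1$ and $\la_2w_2$ be
two distinct elements. Write $\Sigma_\nu=\Sigma_{w_\nu}$ and
$\la_\nu=g\hat f_\nu\hat\sigma_\nu$, with $\hat f_\nu\in\overline F$ and
$\hat\sigma_\nu\in\overline\Sigma_\nu$. The equation
\begin{equation}\label{triple}
\sigma f\sigma'=\la_1^{-1}\la_2
\end{equation}
has the solution $(\hat\sigma_1^{-1},\hat f_1^{-1}\hat f_2,\hat\sigma_2)$ in
$\overline\Sigma_1\times\overline F\times\overline\Sigma_2$.

This solution is a limit of solutions in $\Sigma_1\times F\times\Sigma_2$. To
see this, let $\Lambda$ be a normal subgroup of finite index in $\Gamma_0$.
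Choose $\sigma\in\Sigma_1$, $f\in F$, $\sigma'\in\Sigma_2$ congruent to the
three entries modulo $\overline\Lambda$. The set
$$\sigma(\Sigma_1\cap\Lambda)\ f(F\cap\Lambda)\ \sigma'(\Sigma_2\cap\Lambda)$$
is a translate of a product of three quasiconvex subgroups. It is therefore
closed in $\Gamma_0$. It has $\la_1^{-1}\la_2$ in its closure, so it contains
that element.

In particular, \eqref{triple} has a solution in
$\Sigma_1\times F\times\Sigma_2$. For any such solution,
\begin{equation}\label{congr}
(\la_1w_1,\la_2w_2)=\la_1\sigma\,(w_1,fw_2).
\end{equation}
So by (P1), two distinct walls of $\W(g)$ either form a cross or have disjoint
closures. If all pairs form crosses, then $\W(g)$ has just two elements, and the
claim follows from \eqref{congr}.

Otherwise choose $\la_1w_1$ and $\la_2w_2$ with disjoint closures. Then
\eqref{triple} has only finitely many solutions in
$\Sigma_1\times F\times\Sigma_2$. Indeed, \eqref{congr} prescribes the distance
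from $w_1$ to $fw_2$. As the closures of the walls miss the limit set of $F$,
this leaves finitely many $f$. For each $f$, the element $\sigma$ must carry the
common perpendicular of $w_1$ and $fw_2$ to a prescribed segment, which leaves
finitely many $\sigma$. The profinite solution, being a limit of these, is one
of them. Thus $\hat\sigma_1\in\Gamma_0$ and
$g\in\la_1\hat\sigma_1^{-1}\overline F$. This proves the claim.

Let $\Lambda_m$ be a decreasing cofinal sequence of normal subgroups of finite
index in $\Gamma_0$, and let $\Gamma_m=F\Lambda_m$. Suppose that (a) fails for
infinitely many $\Gamma_m$. Move the offending balls into one compact set by
elements $g_m\in\Gamma_0$. Along a subsequence, $g_m\to g\in\widehat\Gamma_0$,
and the walls of $g_m\Gamma_m\W_0$ meeting this compact set form a fixed finite
set $\mathcal A$. Along a further subsequence, each element of $\mathcal A$ can
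be written $\la w$, with $w\in\W_0$ and $\la\in g_mF\Lambda_m\Sigma_w$ for all
$m$. In the limit, $\mathcal A\subset\W(g)$. By the claim, $\mathcal A$ lies in
one translate of $\W_F$, a contradiction. The same argument with $g_m=1$ and
$\W(1)=\W_F$ shows that (b) holds for all large $m$.
\end{proof}

We can now assemble the construction.

\begin{mtheorem}\label{main}
Let $\Gamma_0\subset Sp(1,1)$ be a torsion-free cocompact arithmetic lattice.
There are a subgroup $\Gamma$ of finite index in $\Gamma_0$ and a smooth path of
homomorphisms $\rho_t:\Gamma\to G$, $t\in[0,1]$, starting at the inclusion, with
the following properties.
\begin{itemize}
\item[(a)] Each $\rho_t$ defines a free, properly discontinuous and cocompact
action on $H^7_3$. The quotients $M_t$ are all diffeomorphic to the standard
$S^3$-bundle $M_0$ over $\Gamma\backslash H^4$.
\item[(b)] No finite cover of $M_1$ has a foliation by timelike totally geodesic
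$3$-manifolds. More generally, no subgroup of finite index in $\rho_1(\Gamma)$
preserves a geodesic fibration of $H^7_3$.
\item[(c)] Every homomorphism $\Gamma\to G$ close enough to $\rho_1$ also
defines a compact quotient with property {\rm(b)}.
\end{itemize}
\end{mtheorem}
\begin{proof}
The number of walls of $\Gamma_0\W_0$ meeting a ball of radius $3$ is bounded.
Hence there is a compact set $Z\subset G$ containing all the elements
$h_x^{-1}b(x,y)h_y$ with $d(x,y)\leq3$, for all subsets of $\Gamma_0\W_0$ as in
example \ref{bend} and all weights at most $\max(\ell_1,\ell_2)$. Let $c,C$ be
given by proposition \ref{model}. Let $R$ be given by lemma \ref{ltg} for $Z$,
$c$ and $C+2c$. Choose $\Gamma$ by proposition \ref{isolate}, for a radius
larger than $R+2$ and larger than all the distances $d(o,\ga_\al o)$.

Put $\W=\Gamma\W_0$. By proposition \ref{isolate} and (P1), two walls of $\W$
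that meet form a cross, and $o$ lies on no wall. Let $\bt(t)$ be a smooth
parametrization of the broken line from $(0,0)$ through $(\ell_1,0)$ to
$(\ell_1,\ell_2)$. Give each wall $(e,\nu)\in\W$ the $\nu$-th coordinate of
$\bt(t)$ as its weight. Let $\rho_t$ be the resulting bending of $\Gamma$.

Let $\ga\in\Gamma\smallsetminus\{1\}$ and $m=\lceil d(o,\ga o)\rceil$. Choose
points $o=x_0,x_1,\dots,x_m=\ga o$ off the walls, so that $x_l$ is within
distance $1$ of the point at distance $l$ from $o$ on the ray through $\ga o$.
Take $h_{x_0}=1$ and $h_{x_m}=\ga$, and put
$$g_l=h_{x_{l-1}}^{-1}b(x_{l-1},x_l)h_{x_l}\in Z .$$
Then $\rho_t(\ga)=g_1\cdots g_m$.

If $0<l'-l\leq R$, the walls of $\W$ meeting $[x_l,x_{l'}]$ lie in a single
translate $\la\W_F$. Give weight zero to the other walls of that translate. The
weights of each of its crosses then lie in $\mathcal T$. By proposition
\ref{model},
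$$\om(g_{l+1}\cdots g_{l'})\geq c\,(l'-l-2)-C .$$
Lemma \ref{ltg} now gives constants $c',C'>0$, independent of $t$, such that
\begin{equation}\label{sharp}
\om(\rho_t(\ga))\geq c'\,d(o,\ga o)-C'\qquad(\ga\in\Gamma).
\end{equation}

We prove (a). Suppose that $g\in G$ maps some point of a given compact subset of
$H^7_3$ into that subset. Then $ghE_0\cap h'E_0\neq0$ for some $h,h'$ in a fixed
compact subset of $G$. By \eqref{zero}, $\om(g)$ is bounded. So \eqref{sharp}
shows that $\Gamma$ acts properly discontinuously on $H^7_3\times[0,1]$. The
action is free because $\Gamma$ is torsion-free. Each $M_t$ is compact by
theorem \ref{known} (c). The map $\Gamma\backslash(H^7_3\times[0,1])\to[0,1]$ is
thus a submersion with compact connected fibres, and so it is a trivial bundle.

We prove (b). By proposition \ref{isolate} (b), the walls of $\W$ separating $o$
from $\ga_\al o$ are the two walls of the cross of the edge $(1,\ga_\al)$. By
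(P3), for $\al>0$ the element $\rho_1(\ga_\al)$ has type $(\al,\kappa)$ up to an
error less than $\ep_0$. Together with \eqref{sharp}, this allows us to apply
theorem \ref{obst} to $\rho_1(\Gamma)$. Since $H^7_3$ is simply connected, a
foliation of a finite cover of $M_1$ by timelike totally geodesic $3$-manifolds
would lift to a geodesic fibration invariant under a subgroup of finite index.

We prove (c). Fix a finite symmetric generating set of $\Gamma$. By
\eqref{sharp}, $\om(\rho_1(\ga))$ is bounded below by an increasing linear
function of the word length. For $\rho$ near $\rho_1$, the same bound, weakened
by $1$, holds on all words up to any prescribed length. Lemma \ref{ltg}, applied
to geodesic words, then gives a linear lower bound for $\om\circ\rho$ on all of
$\Gamma$. The elements $\rho(\ga_\al)$ still have type $(\al,\kappa)$ up to
$\ep_0$. So the preceding arguments apply to $\rho$.
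\end{proof}

The maximal compact subspace of $H^7_3=SO_0(4,4)/SO_0(4,3)$ is the sphere
$E_0\cap H^7_3$. A fibre bundle whose fibres are translates of it is a geodesic
fibration. We obtain the following consequence.

\begin{corollary}
The geometric fibration conjecture is false for the pseudo-hyperbolic space
$H^7_3$. It remains false if one allows passage to finite covers, asks only for
a continuous fibration, and considers only quotients that are deformations of
standard ones.
\end{corollary}

\begin{remark}\upshape
For small $t$, the manifold $M_t$ is still fibred by timelike totally geodesic
spheres. To see this, choose a smooth family of $\rho_t$-equivariant maps
$\phi_t:H^4\to G/K$, where $\phi_0$ is the Hopf fibration. The projections
$$\Gamma\backslash\{(x,z):z\in\phi_t(x)\cap H^7_3\}\longrightarrow M_t$$
form a smooth family of maps between closed manifolds, and the one for $t=0$ is
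a diffeomorphism. So along our path the totally geodesic fibres persist for some
time and are then lost, while the metric stays complete and of constant
curvature.
\end{remark}

\end{document}
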